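\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^{n}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title[Interior of projections and plane sections]{Interior of projections and plane sections of stationary fractal measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 28A80; Secondary 28A75, 28A78, 42B25}
\keywords{Hausdorff dimension, orthogonal projection, interior, plane section, self-similar set}

\begin{abstract}
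We study when the orthogonal projections of a fractal have interior points. The simplest case of our results concerns projections from $\R^3$ to lines.

For a general Borel set, the sharp dimension threshold which makes almost every projection contain an interval is two. We prove that the threshold is one for every self-similar set which is not contained in a plane, with no assumptions on its rotations or overlaps. This follows from a theorem on measures whose small scale structure is stationary. If such a measure has dimension larger than one and vanishes on planes, then \emph{every} set of positive measure has interior points in almost all of its projections. Moreover, \emph{all} plane sections over an open set have nearly the expected dimension or more. The corresponding statement for sets of positive measure in $\R^2$ is false, already for Lebesgue measure.

For projections from $\Rn$ to $m$-planes, the same results hold when the dimension of the measure exceeds $m$ and $n>2m$.
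\end{abstract}

\maketitle

\section{Introduction}

Let $G(n,m)$ be the Grassmannian of $m$-dimensional subspaces of $\Rn$, with its invariant probability measure $\gamma_{n,m}$, and let $P_V$ be the orthogonal projection onto $V$. If $A\subset\Rn$ is a Borel set with $\dim A>m$, then $P_V(A)$ has positive measure for almost all $V$, by the theorems of Marstrand \cite{Mar} and Mattila, see \cite{Mat1}. Falconer and O'Neil \cite{FO} and Peres and Schlag \cite{PS} showed that $P_V(A)$ almost surely has interior points if $\dim A>2m$. The same two thresholds govern the results of Mattila and Orponen \cite{MO} on the intersections $P_V(A)\cap P_V(B)$. As they point out, the number $2m$ cannot be lowered when $m=1$.

We show that for the standard classes of dynamically defined fractals, the Hausdorff dimension only needs to exceed $m$, provided that the dimension of the \emph{affine span} exceeds $2m$. Here is the statement for self-similar sets, that is, attractors of finite families of contracting similarities.

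\begin{thm}\label{main1}
Let $K\subset\Rn$ be a self-similar set with $\dim K>m$ which is not contained in an affine $2m$-plane. Then the following hold for $\gamma_{n,m}$ almost all $V\in G(n,m)$.
\begin{itemize}
\item[(i)] $P_V(K)$ is the closure of its interior in $V$.
\item[(ii)] For every $\sigma<\dim K-m$ there is an open set $U\subset V$, dense in $P_V(K)$, such that $\dim K\cap(V^\perp+v)\geq\sigma$ for every $v\in U$.
\end{itemize}
\end{thm}

The rotation parts of the similarities are arbitrary, and no separation is assumed. In fact the proof uses much less than self-similarity. Let $(X,\lambda)$ be a standard probability space, and let $\mu_\xi$, $\xi\in X$, be probability measures on the closed unit ball of $\Rn$. We call $(\mu_\xi)$ a \emph{stationary family} if there are a finite alphabet $\mathcal A$, maps $T_a\colon X\to X$, probability vectors $(p_a(\xi))_{a\in\mathcal A}$ and homotheties $f_{\xi,a}(z)=r_a(\xi)z+b_a(\xi)$, with ratios in a compact interval $[r_-,r_+]\subset(0,1)$, such that
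\begin{equation}\label{stat}
\mu_\xi=\sum_{a\in\mathcal A}p_a(\xi)\,f_{\xi,a\sharp}\mu_{T_a\xi},
\end{equation}
and $\lambda$ is stationary for the Markov chain which moves from $\xi$ to $T_a\xi$ with probability $p_a(\xi)$. All the data are Borel functions of $\xi$. This is a version of Furstenberg's CP-processes \cite{Fu2} in which the pieces may overlap. Examples are the rotated copies of a self-similar measure, and the conditional measures of a $\times b$-invariant measure given the past. We write $\dim\mu=\inf\{\dim A:\mu(A)>0\}$. Our main result is the following.

\begin{thm}\label{main2}
Let $n>2m$, and let $(\mu_\xi)$ be a stationary family in $\Rn$. Suppose that almost every $\mu_\xi$ has $\dim\mu_\xi>m$ and vanishes on all affine hyperplanes. Then almost every $\mu=\mu_\xi$ has the following property. If $A$ is a Borel set with $\mu(A)>0$, then for $\gamma_{n,m}$ almost all $V\in G(n,m)$:
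\begin{itemize}
\item[(i)] Up to a $\mu$ null set, $A$ is a countable union of compact sets $K$ for which $P_{V\sharp}(\mu|_K)$ has a H\"older continuous density. In particular, $\Int P_V(A)\neq\emptyset$.
\item[(ii)] For every $\sigma<\dim\mu-m$ there is an open set $U\subset V$ with $U\subset P_V(A)$ and $\mu(A\setminus P_V^{-1}(U))=0$, such that
$$\dim A\cap(V^\perp+v)\geq\sigma\quad\text{for every }v\in U.$$
\end{itemize}
The same property holds for every self-similar measure $\mu$ with $\dim\mu>m$ whose support is not contained in a hyperplane.
\end{thm}

The set $A$ need have no structure of its own. When $\mu$ is Lebesgue measure on a cube, Theorem \ref{main2} implies the theorem of Marstrand \cite{Mar2} and Falconer \cite{Fa} that a null set cannot contain a translate of every $k$-plane if $k>n/2$. It can therefore be read as a fractal version of their result. Behind it is an $L^q$ estimate for a $k$-plane maximal operator with respect to $\mu$, Theorem \ref{maximal} below.

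For $m=1$ the hypotheses of Theorem \ref{main2} cannot be relaxed. The inequality $\dim\mu>1$ must be strict, by the Besicovitch--Federer projection theorem. The other two conditions are needed because of the following well-known example, see \cite[Example 11.5]{Mat2}.

\begin{example}\label{mainEx}
Let $\mu$ be Lebesgue measure on a square, and let $A$ be the square with all rational translates of a null set containing a line in every direction removed. Then $A$ has full $\mu$ measure, but all its projections to lines have empty interior. Thus Theorem \ref{main2} fails for $(n,m)=(2,1)$. Placing the square in $\R^3$ shows that the hypothesis on hyperplanes cannot be dropped.
\end{example}

For $m\geq2$ we do not know the optimal range of $n$, and this paper proves nothing when $n\leq2m$.

\begin{question}
Does Theorem \ref{main2} hold whenever $n\geq m+2$?
\end{question}

For Lebesgue measure this contains the problem of $(n,k)$ Besicovitch sets with $k\geq2$, see \cite[Chapter 24]{Mat2}.

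We give two further consequences. The first lowers the threshold in \cite[Theorem 1.1(ii)]{MO} from $2m$ to $m$ for the sets considered here.

\begin{cor}\label{corInt}
Let $\mu$ and $\nu$ be measures of dimension larger than $m$ with the property in Theorem \ref{main2}. If $\mu(A)>0$ and $\nu(B)>0$, then
$$\gamma_{n,m}(\{V\in G(n,m):\Int(P_V(A)\cap P_V(B))\neq\emptyset\})>0.$$
\end{cor}

\begin{cor}\label{corSum}
Let $n>2m$, and let $A_1,\dots,A_n\subset\R$ be compact sets of positive dimension. Suppose that each $A_i$ is either self-similar, or a subset of $[0,1]$ invariant under $x\mapsto b_ix \bmod 1$ for some integer $b_i\geq2$. If $\sum_i\dim A_i>m$, then $A_1v_1+\dots+A_nv_n$ has non-empty interior for almost all $v_1,\dots,v_n\in\R^m$.
\end{cor}

For instance, $A+uB+vC$ contains an interval for almost all $(u,v)$ whenever $A,B,C$ are three such sets with total dimension larger than one. Invariant sets need not contain any non-trivial self-similar subset, so Corollary \ref{corSum} is not a statement about iterated function systems.

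Let us compare with earlier work. For general sets, Hong, Liang and Shen \cite{HLS} have improved the threshold $2m$ in certain ranges with $m\geq2$, using Kakeya maximal estimates. The dimensions of projections of CP-processes were studied by Hochman and Shmerkin \cite{HS}. For planar self-similar sets of dimension larger than one, Shmerkin and Solomyak \cite{SS} proved that the projections have positive length outside a zero-dimensional set of directions; see also \cite{Sh} for $L^q$ estimates. When the rotations are dense in $SO(n)$, $n\geq3$, Jin and Sahlsten \cite{JS} proved that all projections to subspaces of dimension less than $\dim K$ have positive measure, and that almost all sections have the expected dimension. Algom, Rodriguez Hertz and Wang \cite{ARW} obtained regularity of prescribed projections under a spectral gap hypothesis. Interior points have also been found by perturbing the set itself, as in the work of Moreira and Yoccoz \cite{MY} and Takahashi \cite{Ta}, and for random sets \cite{RS}. In our results only the projection is random.

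The proof has three steps. In Section \ref{flatSection} we show that typical slices of $\mu_\xi$ span their fibres, which have dimension $k=n-m$. In Section \ref{sumSection} we deduce that sums of many slices nearly fill $\R^k$. After a set of small measure is discarded, this holds for all slices in an open set of directions. The underlying principle is the flattening of non-planar measures under convolution, due to Hochman \cite{Ho} and Khalil \cite{Kh}, and the passage to nearby directions is in the spirit of \cite{HS}. In Section \ref{contSection} we show that a fibre can only see an oscillation at scale $\delta$ if $k$ phases line up at most scales, and that this has probability about $\delta^k$. This argument is related to those of Dolgopyat \cite{Do} and Tsujii \cite{Ts}. Each direction has only about $\delta^{-m}$ fibres at scale $\delta$, and $k>m$. Theorem \ref{main2} is proved in Section \ref{sectionSection}, and its consequences in Section \ref{appSection}.

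\section{Preliminaries}

We write $k=n-m$, $z=(x,y)\in\R^m\times\R^k$ and $e(t)=e^{2\pi it}$. For an $m\times k$ matrix $\theta$, with Euclidean norm $|\theta|$, let
$$\Pi_\theta(x,y)=x+\theta y.$$
Up to a linear isomorphism of the target, $\Pi_\theta$ is the projection onto a subspace $V_\theta$. The map $\theta\mapsto V_\theta$ is a diffeomorphism onto an open subset of $G(n,m)$ of full measure, and $V_0=\R^m\times\{0\}$. The conclusions of Theorem \ref{main2} are unchanged if $\mu$ is replaced by an invertible affine image.

The conditional measures of $\mu$ on the fibres of a projection are called \emph{slices}. If $\dim\mu>m$, then $\mu$ is a countable sum of restrictions with finite $s$-energy, for some $s>m$. Hence, by \cite[Theorems 9.7 and 10.7]{Mat1}, for almost all $\theta$ the measure $\Pi_{\theta\sharp}\mu$ is absolutely continuous and almost all slices are non-atomic.

We may assume that all ratios in \eqref{stat} equal $1/2$. To see this, use the states $(\xi,r)$, $r_-<r\leq1$, and attach to $(\xi,r)$ the dilate of $\mu_\xi$ by the factor $r$. In one step, iterate \eqref{stat} along a word $u$, possibly empty, until the product $r_u$ of the ratios satisfies $2rr_u\leq1$ for the first time. Then move to the state $(\xi_u,2rr_u)$, where $\xi_u$ is the state reached along $u$. These words have bounded length, and \eqref{stat} holds for the new family with ratio $1/2$. The new chain is obtained by sampling, at time intervals $\log2$, the suspension of the old chain under the roof function $\log(1/r_a)$. So it has the finite stationary measure
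$$h\mapsto\int\sum_ap_a(\xi)\int_{r_a(\xi)}^1h(T_a\xi,r)\,\frac{dr}{r}\,d\lambda\xi,$$
whose marginal on $X$ is equivalent to $\lambda$. By decomposing the stationary measure into ergodic components, we may also assume that the chain is ergodic. Both assumptions are in force in Sections \ref{flatSection}--\ref{sectionSection}, together with the hypotheses of Theorem \ref{main2}.

Iterating \eqref{stat} along the words $u$ of length $|u|=i$ gives
\begin{equation}\label{iterate}
\mu_\xi=\sum_{|u|=i}p_u(\xi)\,\big(z\mapsto b_u(\xi)+2^{-i}z\big)_\sharp\,\mu_{\xi_u}.
\end{equation}
We only consider words with $p_u(\xi)>0$. For these, $b_u=(x_u,y_u)$ satisfies $|b_u|\leq2$. By stationarity, any property of almost every state holds, for almost every $\xi$, at all the states $\xi_u$.

Let $\Omega$ be the space of \emph{paths} $\omega=(\xi,\omega_1,\omega_2,\dots)$, $\omega_i\in\mathcal A$. Let $\PP_\xi$ be the law of the path started at $\xi$, and $\PP=\int\PP_\xi\,d\lambda\xi$. The shift $S$ preserves $\PP$ and is ergodic. We write $\xi_i$ for the state after $i$ steps, and
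$$z(\omega)=\lim_{i\to\infty}b_{\omega_1\dots\omega_i}(\xi),\qquad z_i=z\circ S^i.$$
Under $\PP_\xi$ the point $z$ has law $\mu_\xi$, and $z=b_u+2^{-i}z_i$ with $u=\omega_1\dots\omega_i$. Once $\xi$ and $u$ are known, $\Pi_\theta z$ and $\Pi_\theta z_i$ determine each other. The Markov property therefore gives:
\begin{equation}\label{markov}
\text{given $\xi$, $u$ and $\Pi_\theta z$, the law of $z_i$ is the slice of $\mu_{\xi_i}$ over $\Pi_\theta z_i$.}
\end{equation}

\section{Non-flatness of slices}\label{flatSection}

Call $V\in G(n,m)$ \emph{regular} if, for almost every $\xi$, the measure $P_{V\sharp}\mu_\xi$ is absolutely continuous and almost no slice of $\mu_\xi$ is supported on a proper affine subspace of its fibre.

\begin{pr}\label{regular}
Almost every $V\in G(n,m)$ is regular.
\end{pr}

\begin{proof}
Let $E(\omega,\theta)\subset\R^k$ be the range of the covariance matrix of $y$ with respect to the slice of $\mu_\xi$ over $\Pi_\theta z(\omega)$. By \eqref{markov}, $E(S\omega,\theta)\subset E(\omega,\theta)$ almost surely. The two subspaces have equally distributed dimensions, so they coincide. By ergodicity, $E(\omega,\theta)$ is almost surely equal to a subspace $E(\theta)$.

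Suppose that $E(\theta)\neq\R^k$ for all $\theta$ in a bounded set $\Theta$ of positive measure. Choose measurably a unit vector $w(\theta)\perp E(\theta)$. For almost all $(\xi,\theta)\in X\times\Theta$, let $A_{\xi,\theta}\subset\R^m$ be the set where the density of $\Pi_{\theta\sharp}\mu_\xi$ is positive. There is a function $\varphi_{\xi,\theta}\colon A_{\xi,\theta}\to[-1,1]$ with
\begin{equation}\label{graph}
w(\theta)\cdot y=\varphi_{\xi,\theta}(\Pi_\theta z)\quad\text{for $\mu_\xi$ almost all $z=(x,y)$.}
\end{equation}
We shall show that some $\varphi_{\xi,\theta}$ is affine on a set of positive measure.

Fix a ball $B(0,C)$ containing all the sets $A_{\xi,\theta}$. Let $\mathcal Y\subset L^1\times L^1$ be the closed set of pairs of functions bounded by $1$ and supported in this ball. Put
$$Y(\xi,\theta)=(\one_{A_{\xi,\theta}},\,\varphi_{\xi,\theta}\one_{A_{\xi,\theta}})\in\mathcal Y,$$
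and $Y(\xi,\theta)=0$ for $\theta\notin\Theta$. For $Y=(\alpha,\beta)\in\mathcal Y$ write
$$a_Y(t,h)=\alpha(t)\alpha(t+h),\qquad d_Y(t,h)=\alpha(t)\beta(t+h)-\beta(t)\alpha(t+h).$$
When $Y=(\one_A,\varphi\one_A)$, the function $d_Y(\cdot,h)$ equals $\varphi(t+h)-\varphi(t)$ on $A\cap(A-h)$ and vanishes elsewhere. For $\tau\in\R^m$ define
$$D_\tau(Y,Y')=\iint|d_Y(t,h)a_{Y'}(t+\tau,h)-a_Y(t,h)d_{Y'}(t+\tau,h)|\,dt\,dh.$$
This is Lipschitz on $\mathcal Y\times\mathcal Y$, uniformly in $\tau$, and it vanishes for $|\tau|>2C$.

By \eqref{iterate} and \eqref{graph}, for $|u|=i$ and almost all $t\in A_{\xi_u,\theta}$,
$$\varphi_{\xi,\theta}(\Pi_\theta b_u+2^{-i}t)=w(\theta)\cdot y_u+2^{-i}\varphi_{\xi_u,\theta}(t).$$
Compare this identity for two words $u,u'$ of length $i$, and let $\tau=2^i\Pi_\theta(b_u-b_{u'})$. The difference $\varphi_{\xi_u,\theta}(t)-\varphi_{\xi_{u'},\theta}(t+\tau)$ is almost everywhere constant on its domain. Hence, for almost all $(\xi,\theta)$ and all such $u,u'$,
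\begin{equation}\label{defect}
D_{2^i\Pi_\theta(b_u-b_{u'})}\big(Y(\xi_u,\theta),Y(\xi_{u'},\theta)\big)=0.
\end{equation}

Now choose $\theta$ uniformly in $\Theta$ and, independently, $\omega$ according to $\PP$. Choose a second path $\omega'$ from the same state $\xi$, as a conditionally independent copy of $\omega$ given $\xi$, $\theta$ and $\Pi_\theta z(\omega)$. Let $u,u'$ be the first $i$ letters of $\omega,\omega'$, and put $Y_i=Y(\xi_u,\theta)$, $Y_i'=Y(\xi_{u'},\theta)$. Both have the same law $\kappa$, which does not depend on $i$. We claim that
\begin{equation}\label{inprob}
D(Y_i,Y_i'):=\int D_\tau(Y_i,Y_i')\,d\tau\to0\quad\text{in probability.}
\end{equation}

Let $g$ be an independent matrix, uniform in the ball $\{|g|\leq H\}$, and apply \eqref{defect} at $\theta'=\theta+2^{-i}g$. The subscript there becomes
$$\tau'=2^i\Pi_\theta(b_u-b_{u'})+g(y_u-y_{u'}).$$
The first term has norm at most $2C$, because $\Pi_\theta z(\omega)=\Pi_\theta z(\omega')$. Translations are continuous in $L^1$, and the law of $(\xi_u,\theta,g)$ does not depend on $i$. Therefore $\EE\|Y(\xi_u,\theta')-Y_i\|_1\to0$, and likewise for $u'$. It follows that $\EE D_{\tau'}(Y_i,Y_i')\to0$ for each fixed $H$. The slices are non-atomic, so given $\epsilon>0$ there is $c>0$ such that $|y_u-y_{u'}|\geq c$ with probability at least $1-\epsilon$, for all large $i$. If $H$ is large enough in terms of $c$, then on this event the conditional density of $\tau'$, given $\theta,\omega,\omega'$, is bounded below on $B(0,2C)$. This proves \eqref{inprob}.

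The laws of the pairs $(Y_i,Y_i')$ are tight, since their marginals are fixed. Any weak limit is a coupling of $\kappa$ with itself under which the continuous function $D$ vanishes almost surely. We thus find
$$Y=Y(\xi,\theta)=(\one_A,\varphi\one_A),\qquad Y'=(\one_{A'},\varphi'\one_{A'}),$$
such that $D(Y,Y')=0$, the sets $A,A'$ have positive measure, \eqref{graph} holds, and $\mu_\xi$ vanishes on hyperplanes. The equation $D(Y,Y')=0$ says that
$$\varphi(t+h)-\varphi(t)=\varphi'(t'+h)-\varphi'(t')$$
for almost all $(t,t',h)$ for which both sides are defined. For small $h$, the sets $A\cap(A-h)$ and $A'\cap(A'-h)$ have positive measure. So, for almost all small $h$,
$$d_Y(\cdot,h)=\ell(h)\,a_Y(\cdot,h)\ \text{ a.e.,}\quad\text{where }\ \ell(h)=\frac{\int d_Y(t,h)\,dt}{\int a_Y(t,h)\,dt}.$$
By continuity in $L^1$ this holds for all small $h$, and $\ell$ is continuous. The set $A\cap(A-h)\cap(A-h-h')$ has positive measure for small $h,h'$, whence $\ell(h+h')=\ell(h)+\ell(h')$. Thus $\ell$ agrees near the origin with a linear map, which we again call $\ell$. Then $\varphi-\ell$ is almost everywhere constant on the intersection of $A$ with any small ball. By \eqref{graph}, $\mu_\xi$ gives positive mass to a level set of the non-zero linear functional $(x,y)\mapsto w(\theta)\cdot y-\ell(x+\theta y)$. This is a contradiction.
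\end{proof}

\section{Sums of slices}\label{sumSection}

Fix a regular subspace, and rotate the coordinates so that it is $V_0=\R^m\times\{0\}$. We say that a word \emph{meets} $G\subset\Omega$ if it is the beginning of a path in $G$, from the initial state under consideration. The aim of this section is the following estimate, which holds for all fibres and all directions near $V_0$.

\begin{pr}\label{uniform}
There is an integer $j\geq1$ such that for every $0<\eta<1$ there are $r>0$ and countably many Borel sets $G\subset\Omega$, covering $\PP$ almost all of $\Omega$, with the following property. Let $N\geq N_0(G)$, $i+\ell\leq N$, $|\theta|\leq r$ and $t\in\R^m$. For almost every $\xi$, and all words $u$ of length $i$, consider
\begin{equation}\label{slab}
\nu=2^{m\ell}\sum_vp_v(\xi_u)\,\delta_{y_v(\xi_u)},
\end{equation}
where $v$ runs over the words of length $\ell$ such that $uv$ meets $G$ and $|\Pi_\theta b_v(\xi_u)-t|\leq2^{-\ell}$. Then
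\begin{equation}\label{bounds}
\nu(\R^k)\leq2^{\eta N},\qquad\sup_y\nu^{*j}(B(y,2^{-\ell}))\leq2^{\eta N}2^{-(k-1/10)\ell}.
\end{equation}
The null set of states $\xi$ is independent of $\theta$ and $t$.
\end{pr}

It is essential that $j$ does not depend on $\eta$. We begin with a lemma on martingales.

\begin{lemma}\label{sums}
Given $c,\epsilon\in(0,1)$, there are $j$ and $C$ with the following property. Let $Y_1,\dots,Y_j$ be random vectors in $\R^k$, defined on independent probability spaces with filtrations $(\mathcal F^l_i)_{i\geq0}$, such that $|Y_l-\EE(Y_l|\mathcal F^l_i)|\leq2^{1-i}$. Call $i$ \emph{degenerate} for $Y_l$ if the inequality $\Cov(Y_l|\mathcal F_i^l)\geq c4^{-i}I$ fails. Let $E$ be the event that, for each $l$, at most $\epsilon L$ of the indices $0\leq i\leq L$ are degenerate for $Y_l$. Then for all $y\in\R^k$ and $L\geq1$,
$$\PP\big(E\cap\{Y_1+\dots+Y_j\in B(y,2^{-L})\}\big)\leq C2^{-(k-(2k+1)\epsilon)L}.$$
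\end{lemma}

\begin{proof}
Take $j=4^B$, with $B$ a large integer, and assume $L\geq B$. Call $i$ \emph{bad} if it is degenerate for more than half of the $Y_l$. On $E$ at most $2\epsilon L$ indices $i\leq L$ are bad, so some residue class modulo $B$ contains at most $2\epsilon L/B$ of them. At the cost of a factor $B$, we may fix this class. List its elements in $[0,L]$ as $i_0<\dots<i_p$, and put $s_a=2^{-i_0-aB}$ for $a\geq-1$. Note that $\sqrt j\,s_a=s_{a-1}$. Define
$$M_a=\sum_l\EE(Y_l|\mathcal F^l_{i_a})\quad(0\leq a\leq p),\qquad M_{p+1}=\sum_lY_l.$$

Condition on all the $\mathcal F^l_{i_a}$. Then $\Delta_a=M_{a+1}-M_a$ is a sum of $j$ independent centred vectors of norm at most $2s_a$. By Hoeffding's inequality, the probability that $|\Delta_a|\geq\rho s_{a-1}$ is at most $C_1e^{-\rho^2/C_1}$. Here and below $C_1,C_2$ depend only on $c$ and $k$.

If $i_a$ is not bad and $B$ is large, at least half of the summands have covariance at least $(c-4^{1-B})s_a^2I\geq(c/2)s_a^2I$. After division by $s_a$, their characteristic functions are bounded by $1-c'|\zeta|^2$ for $|\zeta|\leq c'$, where $c'=c'(c,k)>0$. Esseen's inequality \cite{Es} then shows that $\Delta_a$ lies in any given ball of radius $s_a$ with probability at most $C_1j^{-k/2}=C_12^{-kB}$.

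Let $W_a=2^{-kB}$ if $i_a$ is bad, and $W_a=1$ otherwise. Put
$$Q_a=\sup_y\EE\big(W_0\cdots W_{a-1}\one_{\{M_a\in B(y,s_{a-1})\}}\big),\qquad Q_0\leq1.$$
Split the values of $M_a-y$ into a grid of cubes of diameter $s_{a-1}$. The two bounds above give
$$Q_{a+1}\leq Q_a\sum_{v\in\mathbb Z^k}C_2\min\{2^{-kB},e^{-|v|^2/C_2}\}\leq2^{-(k-\epsilon)B}Q_a$$
for large $B$, since the sum is $O(B^{k/2}2^{-kB})$. Now $s_p\geq2^{-L}$ and $p+1\geq L/B-1$, while $W_0\cdots W_p\geq2^{-2k\epsilon L}$ on the event considered. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{uniform}]
Let $f_\xi$ be the density of $\Pi_{0\sharp}\mu_\xi$, and put $\epsilon=1/(10(2k+1))$. Let $\Gamma\subset\Omega$ be the set of paths for which the covariance of $y$ on the slice of $\mu_\xi$ over $x(\omega)$ is at least $cI$. Since $V_0$ is regular, we can choose $c\in(0,1)$ with $\PP(\Gamma)>1-\epsilon$. Let $j$ be given by Lemma \ref{sums}. Condition $\PP$ on $(\xi,x)$, and use the filtration generated by the letters of the path. By \eqref{markov}, the vector $y$ satisfies the hypothesis of the lemma, and $i$ is degenerate exactly when $S^i\omega\notin\Gamma$.

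\emph{Step 1: one block.} Say that $\omega$ is \emph{$L$-typical} if $f_\xi(x(\omega))\leq L$ and $S^i\omega\notin\Gamma$ for at most $\epsilon L$ indices $0\leq i\leq L$. By the ergodic theorem, the probability of this tends to $1$ as $L\to\infty$. A \emph{block} is a pair $(\xi,v)$ with $|v|=L$. It is \emph{good} if at least half of the $\PP_\xi$ measure of the paths beginning with $v$ is $L$-typical, and \emph{bad} otherwise. The probability that the first block of a path is bad tends to $0$. Give good blocks the weight $W(\xi,v)=1$ and bad blocks the weight $W(\xi,v)=2^{-nL}$, and set
$$\beta_{\xi,t}=2^{mL}\sum_{|v|=L,\ |x_v(\xi)-t|\leq7\cdot2^{-L}}W(\xi,v)\,p_v(\xi)\,\delta_{y_v(\xi)}.$$

We claim that for large $L$, any $j$ measures $\beta_1,\dots,\beta_j$ of this form, with the states outside a fixed null set, satisfy
\begin{equation}\label{block}
\begin{split}
\beta_1(\R^k)&\leq2^{\eta L/3},\\
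\beta_1*\dots*\beta_j\big(B(y,(2j+1)2^{-L})\big)&\leq2^{\eta L/3}2^{-(k-1/10)L}.
\end{split}
\end{equation}
The bad blocks contribute mass at most $2^{-kL}$ to each $\beta_l$. For a good block, $p_v(\xi)$ is at most twice the measure of the $L$-typical paths beginning with $v$. These paths have $|x-t|\leq8\cdot2^{-L}$, $|y-y_v|\leq2^{-L}$ and $f_\xi(x)\leq L$. Disintegrating with respect to $x$, we see that the good part of $\beta_l$ has mass $O(L)$. Apply Lemma \ref{sums} for each choice of the $j$ values of $x$. It shows that the convolution of the good parts gives mass $O_j(L^j2^{-(k-1/10)L})$ to the ball in \eqref{block}. The terms with a bad factor have total mass $O_j(L^j2^{-kL})$. This proves \eqref{block}.

\emph{Step 2: the sets $G$.} Let $\rho=\eta/(3jn)$. Fix $L$ so large that \eqref{block} holds and the first block is bad with probability less than $\rho$. Put $r=2^{-L}$. For $0\leq i_0<L$ and $N_1\geq1$, let $G$ be the set of paths such that, for every $N\geq N_1$, at most $\rho N/L$ of the blocks
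$$(\xi_a,\omega_{a+1}\dots\omega_{a+L}),\qquad a\equiv i_0\bmod L,\quad a+L\leq N,$$
are bad. By the ergodic theorem for $S^L$, the frequency of bad blocks almost surely converges along each residue class. By the ergodicity of $S$, the average of these $L$ limits is less than $\rho$. So the sets $G$ cover almost all paths.

\emph{Step 3: iteration.} Let $N\geq N_1$, and choose $j$ independent continuations $v^1,\dots,v^j$ of $u$, of length $\ell$. Then $2^{-jm\ell}\nu^{*j}(B(y,2^{-\ell}))$ is the probability that every $uv^l$ meets $G$ and
\begin{equation}\label{constraints}
|\Pi_\theta b_{v^l}-t|\leq2^{-\ell}\ \ (1\leq l\leq j),\qquad\Big|\sum_ly_{v^l}-y\Big|\leq2^{-\ell}.
\end{equation}
Between the depths $i$ and $i+\ell$ there are $p$ complete blocks in the class $i_0$, where $\ell/L-2\leq p\leq\ell/L$. If every $uv^l$ meets $G$, the product of the weights of these $jp$ blocks is at least $2^{-jn\rho N}=2^{-\eta N/3}$.

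Reveal the letters in order, and suppose that those before a given block are known. Since $|\theta|\leq2^{-L}$, the conditions \eqref{constraints} confine the $x$-coordinate of the translation part of each of the $j$ next blocks to a known ball of radius $7\cdot2^{-L}$. They also confine the sum of the $j$ corresponding $y$-coordinates to a known ball of radius $(2j+1)2^{-L}$. By \eqref{block}, the weighted conditional probability of this is at most $2^{-jmL+\eta L/3-(k-1/10)L}$. Multiplying over the blocks gives
$$\nu^{*j}(B(y,2^{-\ell}))\leq C_{j,L}\,2^{2\eta N/3}\,2^{-(k-1/10)\ell}.$$
The same argument with one continuation and the first bound in \eqref{block} gives $\nu(\R^k)\leq C_L2^{2\eta N/3}$. The constants are absorbed when $N$ is large.
\end{proof}

\section{Continuity of projections}\label{contSection}

We keep the regular subspace $V_0$ and the integer $j$ of Proposition \ref{uniform}. Set
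$$q=2j,\qquad J=4(mq+k),$$
and apply that proposition with any $\eta\leq1/(10jJ)$. Fix a Schwartz function $\phi$ on $\R^m$ with $\widehat\phi=1$ on $B(0,1)$ and $\widehat\phi=0$ outside $B(0,2)$. Let $\phi_N(t)=2^{mN}\phi(2^Nt)$ and $\psi_N=\phi_N-\phi_{N-1}$. Thus $\psi_N(t)=2^{mN}\psi(2^Nt)$, where $\widehat\psi$ is supported in $\{1/2\leq|\zeta|\leq2\}$.

\begin{thm}\label{maximal}
There is a neighbourhood $\Theta$ of $\theta=0$ such that the following holds for almost every $\xi$ and each set $G$ of Proposition \ref{uniform}. If $g$ is a Borel function on $\Omega$ which vanishes outside $G$, and
$$F_N(\theta,t)=\int\psi_N(t-\Pi_\theta z)\,g\,d\PP_\xi,$$
then
$$\int_\Theta\sup_t|F_N(\theta,t)|^q\,d\theta\lesssim2^{-N/2}\int|g|^q\,d\PP_\xi,\qquad N\geq1.$$
The implicit constant is independent of $N$ and $g$.
\end{thm}

\begin{proof}
We may assume that $N$ is large. Put $\ell=\lfloor N/J\rfloor$ and $R=2^\ell$, so that $R^J\sim2^N$. Implicit constants may depend on $J$ and $r$.

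\emph{Step 1: a Fourier estimate for one slice.} Let $\nu$ be as in \eqref{slab}, with this $\ell$, and let $c$ be a complex function of the word $v$. We regard $\nu$ also as a measure on words. For any fixed $C$,
\begin{equation}\label{extension}
\int_{|\varphi|\leq CR}\Big|\int c(v)\,e(-\varphi\cdot y_v)\,d\nu v\Big|^q\,d\varphi\lesssim R^{1/5}\int|c|^q\,d\nu.
\end{equation}
Indeed, majorise the indicator of the ball by a function whose Fourier transform is supported in $B(0,1/R)$. The left side is then $\lesssim R^k\sum_Q[(|c|\nu)^{*j}(Q)]^2$, where $Q$ runs over a grid of cubes of side $1/R$. By the Cauchy--Schwarz inequality,
$$[(|c|\nu)^{*j}(Q)]^2\leq\nu^{*j}(Q)\,(|c|^2\nu)^{*j}(Q).$$
By \eqref{bounds} and H\"older's inequality, the left side of \eqref{extension} is therefore
$$\lesssim2^{\eta N}R^{1/10}\Big(\int|c|^2\,d\nu\Big)^j\leq2^{j\eta N}R^{1/10}\int|c|^q\,d\nu.$$
Finally, $2^{j\eta N}\lesssim R^{1/10}$.

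\emph{Step 2: a model operator.} Let $h_0,\dots,h_{J-1}$ be independent matrices, uniform in $[-1,1]^{mk}$. With $r_0=r/(2\sqrt{mk})$, define
$$\vartheta_l=r_0\sum_{a<l}R^{-a}h_a\quad(0\leq l\leq J),\qquad\theta=\vartheta_J.$$
Then $|\vartheta_l|\leq r$ and $|\theta-\vartheta_l|\lesssim R^{-l}$. The density of $\theta$ is bounded below on $\Theta=(-r_0/2,r_0/2)^{mk}$. We write $\EE_h$ for the expectation in these matrices.

Cut the path into $J$ words of length $\ell$ and a remainder. This gives
$$z=\sum_{l=0}^JR^{-l}B_l,$$
where $B_0,\dots,B_{J-1}$ are the translation parts of the successive words, and $B_J=z_{J\ell}$. All have norm at most $2$. Fix $\zeta\in\R^m$ with $|\zeta|\sim1$, a constant $C_1$, and a function $\tilde g$ vanishing outside $G$. For a word $u$ of length $i\ell$, $0\leq i\leq J-1$, define
\begin{align*}
T_u(t)=R^{m(J-1-i)}\,\EE_\xi\Big[\,\tilde g\;&e\Big(-\sum_{l=i}^{J-1}R^{J-l}\zeta\cdot\Pi_{\vartheta_{J-l}}B_l\Big)\\
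&\times\one\Big\{\Big|t-\sum_{l=i}^{J-1}R^{i-l}\Pi_{\vartheta_{J-1-l}}B_l\Big|\leq C_1R^{i+1-J}\Big\}\ \Big|\ u\Big].
\end{align*}
Note that the phase uses one more digit of $\theta$ than the cutoff does. The function $T_u$ depends only on $h_0,\dots,h_{J-1-i}$. It is supported in a ball $|t|\leq C_2$, and it vanishes unless $u$ meets $G$. We claim that
\begin{equation}\label{model}
\EE_h\int|T_\emptyset(t)|^q\,dt\lesssim R^{-(J-1)(k-1/5)}\int|\tilde g|^q\,d\PP_\xi.
\end{equation}

For $i\leq J-2$, write $\vartheta=\vartheta_{J-1-i}$ and $h=h_{J-1-i}$. Let $v$ run over the words of length $\ell$ from the state $\xi_u$. Since $\vartheta_{J-i}=\vartheta+r_0R^{i+1-J}h$, we have
$$T_u(t)=R^m\sum_vp_v\,c(v)\,e(-\varphi\cdot y_v),$$
where
$$c(v)=e(-R^{J-i}\zeta\cdot\Pi_\vartheta b_v)\,T_{uv}\big(R(t-\Pi_\vartheta b_v)\big),\qquad\varphi=r_0R\,h^{T}\zeta.$$
The coefficients $c(v)$ do not depend on $h$. The vector $\varphi\in\R^k$ has norm $\lesssim R$ and a density $\lesssim R^{-k}$. Only words with $|\Pi_\vartheta b_v-t|\leq C_2/R$ contribute, so the sum splits into boundedly many sums of the form treated in \eqref{extension}. Averaging in $h$ alone, we get
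$$\EE\,|T_u(t)|^q\lesssim R^{-k+1/5}\,R^m\sum_vp_v\big|T_{uv}\big(R(t-\Pi_\vartheta b_v)\big)\big|^q.$$
Integration in $t$ and in the remaining matrices gives
$$\EE_h\int|T_u|^q\,dt\lesssim R^{-k+1/5}\sum_vp_v\,\EE_h\int|T_{uv}|^q\,dt.$$
For $i=J-1$ we have $\int|T_u|^q\,dt\lesssim\EE_\xi(|\tilde g|^q\,|\,u)$. Iterating $J-1$ times proves \eqref{model}.

\emph{Step 3: comparison with the model.} Put $\Pi'=\sum_{l<J}R^{-l}\Pi_{\vartheta_{J-1-l}}B_l$. We can choose $C_1$ so that $|\Pi_\theta z-\Pi'|\leq(C_1-1)R^{1-J}$. Insert the cutoff $\one\{|t-\Pi'|\leq C_1R^{1-J}\}$ into the integral defining $F_N$. Where the cutoff vanishes, $2^N|t-\Pi_\theta z|\gtrsim R$. As $\psi$ is a Schwartz function, the error has $L^q(dt)$ norm $\lesssim_M R^{-M}\|g\|_{L^1(\PP_\xi)}$ for every $M$.

In the main term, use Fourier inversion to write $\psi(2^N(t-\Pi_\theta z))$ as an integral of the functions $e(R^J\zeta\cdot(t-\Pi_\theta z))$, $|\zeta|\sim1$, against a measure of bounded total variation. Let $Y_l\in\R^k$ be the $y$-coordinate of $B_l$. Then
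$$R^J\zeta\cdot\Pi_\theta z=\sum_{l=0}^{J-1}R^{J-l}\zeta\cdot\Pi_{\vartheta_{J-l}}B_l+\zeta\cdot\Pi_0B_J+\sum_{l=0}^J\kappa_l\cdot Y_l,$$
where $\kappa_l=R^{J-l}(\theta-\vartheta_{J-l})^T\zeta$. These vectors are bounded and do not depend on the path. Expand
$$e\Big(-\sum_l\kappa_l\cdot Y_l\Big)=\sum_\alpha c_\alpha Y^\alpha$$
as a power series in $Y=(Y_0,\dots,Y_J)$. The coefficients depend on $\zeta$ and the $h_a$, and $\sum_\alpha2^{|\alpha|}\sup|c_\alpha|\lesssim1$. Each term is an instance of $T_\emptyset$ with
$$\tilde g=g\,e(-\zeta\cdot\Pi_0B_J)\,Y^\alpha,$$
which does not depend on the $h_a$. The normalisations of $F_N$ and $T_\emptyset$ differ by a factor $\sim R^m$. Minkowski's inequality and \eqref{model} now yield
$$\int_\Theta\int|F_N(\theta,t)|^q\,dt\,d\theta\lesssim R^{mq-(J-1)(k-1/5)}\int|g|^q\,d\PP_\xi.$$
By Bernstein's inequality, $\sup_t|F_N|^q\lesssim R^{mJ}\int|F_N|^q\,dt$. Here we finally use $k\geq m+1$:
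$$mJ+mq-(J-1)(k-1/5)\leq mq+k-4J/5\leq-J/2.\qedhere$$
\end{proof}

\section{Plane sections}\label{sectionSection}

We now prove Theorem \ref{main2} for stationary families. Self-similar measures are treated in the next section.

\begin{proof}[Proof of Theorem \ref{main2}]
Fix $\tau>0$. For each regular subspace $V_0$, apply Proposition \ref{uniform} and Theorem \ref{maximal} with
$$\eta=\min\{1/(10jJ),\ \tau/(4qn)\}.$$
We obtain a neighbourhood of $V_0$. Countably many of these neighbourhoods cover all regular subspaces, and hence almost all of $G(n,m)$ by Proposition \ref{regular}. We only use countably many values of $\tau$. So we may fix $\xi$ such that, for all these choices, both results apply and the sets $G$ cover $\PP_\xi$ almost all paths. It suffices to work in one neighbourhood $\Theta$.

Let $\mu=\mu_\xi$, let $\mu(A)>0$, and let $m<s<\dim\mu$. Denote by $w_G$ the Radon--Nikodym derivative of $z_\sharp(\PP_\xi|_G)$ with respect to $\mu$. Then $\sum_Gw_G\geq1$ almost everywhere. Up to a null set, $A$ is therefore a countable union of compact sets $K$ such that, for some $G$ and $C$ depending on $K$,
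\begin{equation}\label{goodK}
w_G(z)\geq1/C\quad\text{and}\quad\mu(B(z,\rho))\leq C\rho^s\qquad\text{for all }z\in K,\ \rho>0.
\end{equation}

Fix such a $K$. For a dyadic cube $Q$ of side $2^{-i}$, $i\geq0$, put $\mu_Q=\mu|_{K\cap Q}$. Then $\mu_Q=z_\sharp(g_Q\PP_\xi)$ with $g_Q=\one_G\cdot(\one_{K\cap Q}/w_G)\circ z$. For each $i$ the functions $g_Q$ are bounded by $C$ and have disjoint supports. Theorem \ref{maximal} gives
$$\sum_{i\leq N}\ \sum_{Q\text{ of side }2^{-i}}\int_\Theta\|\psi_N*\Pi_{\theta\sharp}\mu_Q\|_\infty^q\,d\theta\lesssim N2^{-N/2}.$$
By the Borel--Cantelli lemma, for almost every $\theta\in\Theta$,
\begin{equation}\label{decay}
\|\psi_N*\Pi_{\theta\sharp}\mu_Q\|_\infty\lesssim_\theta2^{-N/(4q)}\qquad\text{whenever }i\leq N.
\end{equation}
By the Littlewood--Paley characterisation of H\"older spaces, $\Pi_{\theta\sharp}\mu_Q$ has a H\"older continuous density $f_Q$. Summing over the unit cubes, we see that $\Pi_{\theta\sharp}(\mu|_K)$ has a H\"older continuous density $f$. The open set $\{f>0\}$ is contained in $\Pi_\theta(K)$ and carries $\Pi_{\theta\sharp}(\mu|_K)$. This proves (i).

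For (ii), we estimate $f_Q$ when $Q$ has side $2^{-i}$ and meets $K$, with $i$ large. Take $N=4qni$. The frequencies above $2^N$ contribute $\lesssim2^{-ni}$, by \eqref{decay}. Hence
$$\|f_Q\|_\infty\lesssim2^{-ni}+\sup_t2^{mN}\mu_Q\big(\Pi_\theta^{-1}B(t,2^{-N})\big).$$
Decompose $\mu_Q$ according to the first $i$ letters $u$ of the path. Only words with $b_u$ within $2^{-i}$ of $Q$ contribute. By \eqref{iterate} and \eqref{goodK}, their total probability is $\lesssim2^{-si}$. For each of them apply the first bound in \eqref{bounds}, with $\ell=N-i$. The result is
\begin{equation}\label{frostman}
\|f_Q\|_\infty\lesssim2^{-ni}+2^{-si}\,2^{mi}\,2^{\eta N}\lesssim2^{-(s-m-\tau)i}.
\end{equation}

Now let $t$ be any point with $f(t)>0$. The restrictions of $2^{mN}\mu$ to $K\cap\Pi_\theta^{-1}B(t,2^{-N})$ have total masses converging to a positive multiple of $f(t)$, as $N\to\infty$. Let $\mu_t$ be a weak limit of a subsequence. It is a non-zero measure on $K\cap\Pi_\theta^{-1}\{t\}$, and by \eqref{frostman} it gives mass $\lesssim\rho^{s-m-\tau}$ to every ball of radius $\rho\leq1$. Thus
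$$\dim K\cap\Pi_\theta^{-1}\{t\}\geq s-m-\tau.$$
Let $U$ be the union of the sets $\{f>0\}$ over the countably many $K$. Letting $s\uparrow\dim\mu$ and $\tau\downarrow0$ along sequences proves (ii).
\end{proof}

\section{Self-similar sets, intersections and sums}\label{appSection}

Let $\mu=\sum_ap_af_{a\sharp}\mu$ be a self-similar measure, with $p_a>0$ and $f_a(z)=r_aO_az+b_a$. After scaling, its support $K$ lies in the unit ball. Let $X$ be the closed subgroup of $O(n)$ generated by the $O_a$, with Haar measure. The measures $\mu_O=O_\sharp\mu$ form a stationary family, with $T_aO=OO_a$ and $f_{O,a}(z)=r_az+Ob_a$. If the conclusion of Theorem \ref{main2} holds for one $\mu_O$, then it holds for $\mu$.

It remains to check the standard fact that $\mu$ vanishes on hyperplanes if $K$ is not contained in one. Let $d$ be the least dimension of an affine subspace of positive mass. Distinct $d$-planes meet in null sets, so the $d$-planes of maximal mass form a finite non-empty family. The identity $\mu(W)=\sum_ap_a\mu(f_a^{-1}W)$ shows that each $f_a$ permutes this family. Its union therefore contains $K$. By Baire's theorem, some $f_u(K)$ lies in a single $d$-plane, and so $d=n$. This completes the proof of Theorem \ref{main2}.

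\begin{proof}[Proof of Theorem \ref{main1}]
Translate $K$ so that its affine span is a linear subspace $W$. For almost every $V$, the restriction of $P_V$ to $W$ is, up to an isomorphism, the projection onto a uniformly distributed $m$-plane in $W$. So we may assume that $W=\Rn$ and $n>2m$.

Let $m<s<\dim K$, and take a closed ball $B$ mapped into itself by every $f_a$. For small $\rho$, consider the minimal words $u$ with $r_u\leq\rho$, and choose a maximal disjoint subfamily of the balls $f_u(B)$. If $s<s'<\dim K$, it has at least $\rho^{-s'}$ members, since a bounded enlargement of it covers $K$. The corresponding maps are strongly separated and have ratios comparable to $\rho$. Their attractor is an $O(\rho)$-dense subset of $K$. For small $\rho$ it is thus not contained in a hyperplane, and the self-similar measure $\mu$ with equal weights has $\dim\mu>s$.

Apply Theorem \ref{main2} to each of the countably many measures $f_{u\sharp}\mu$, with $A=f_u(K)$. Every non-empty relatively open subset of $K$ contains some $f_u(K)$. So the union of the resulting open sets is dense in $P_V(K)$. This proves (i), and letting $s\uparrow\dim K$ along a sequence proves (ii).
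\end{proof}

\begin{proof}[Proof of Corollary \ref{corInt}]
Passing to compact subsets, we may assume that $\mu|_A$ and $\nu|_B$ have finite $m$-energy. By \cite[Theorem 3.2]{MO}, for a set of $V$ of positive measure the densities of their projections are simultaneously positive on a set of positive $\mathcal H^m$ measure. By Theorem \ref{main2}, for almost all such $V$, almost every point of this set is interior to both $P_V(A)$ and $P_V(B)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corSum}]
Up to scaling, each $A_i$ carries a stationary family of measures with dimension positive and as close to $\dim A_i$ as we like. For self-similar sets this was shown above. An invariant set carries an ergodic invariant measure of entropy $\dim A_i\cdot\log b_i$, by \cite{Fu1} and the variational principle. Consider the associated two-sided stationary sequence of digits. Let $\xi$ be its past, and let $\mu_\xi$ be the conditional law of the number formed by the future digits. This is a stationary family carried by $A_i$. By the ergodic theorem, almost every $\mu_\xi$ has dimension $\dim A_i$.

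Reduce each of these $n$ families to ratio $1/2$, as in Section 2. Their product, scaled to fit in the unit ball, is a stationary family in $\Rn$. Its members have dimension larger than $m$. They vanish on hyperplanes by Fubini's theorem, since the factors are non-atomic. Almost every member is carried by the image of $A_1\times\dots\times A_n$ under an invertible diagonal map. By Theorem \ref{main2}, almost every linear map $\Rn\to\R^m$ sends $A_1\times\dots\times A_n$ to a set with non-empty interior, which is the claim.
\end{proof}

\begin{thebibliography}{ARW}
\bibitem[ARW]{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Smooth projections of self-similar measures}, arXiv:2607.15635.
\bibitem[Do]{Do} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998), 357--390.
\bibitem[Es]{Es} C.-G. Esseen, \emph{On the Kolmogorov--Rogozin inequality for the concentration function}, Z. Wahrsch. Verw. Gebiete 5 (1966), 210--216.
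\bibitem[Fa]{Fa} K. J. Falconer, \emph{Continuity properties of $k$-plane integrals and Besicovitch sets}, Math. Proc. Cambridge Philos. Soc. 87 (1980), 221--226.
\bibitem[FO]{FO} K. J. Falconer and T. C. O'Neil, \emph{Convolutions and the geometry of multifractal measures}, Math. Nachr. 204 (1999), 61--82.
\bibitem[Fu1]{Fu1} H. Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory 1 (1967), 1--49.
\bibitem[Fu2]{Fu2} H. Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems 28 (2008), 405--422.
\bibitem[Ho]{Ho} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy in $\R^d$}, arXiv:1503.09043.
\bibitem[HS]{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012), 1001--1059.
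\bibitem[HLS]{HLS} G.-D. Hong, C.-W. Liang and C.-Y. Shen, \emph{On the Peres--Schlag orthogonal projection problem and Kakeya-type sets}, arXiv:2607.00366.
\bibitem[JS]{JS} X. Jin and T. Sahlsten, \emph{Absolute continuity of projections and dimension conservation for self-similar sets and measures}, arXiv:2609.29301.
\bibitem[Kh]{Kh} O. Khalil, \emph{Exponential mixing via additive combinatorics}, arXiv:2305.00527.
\bibitem[Mar1]{Mar} J. M. Marstrand, \emph{Some fundamental geometrical properties of plane sets of fractional dimensions}, Proc. London Math. Soc. (3) 4 (1954), 257--302.
\bibitem[Mar2]{Mar2} J. M. Marstrand, \emph{Packing planes in $\R^3$}, Mathematika 26 (1979), 180--183.
\bibitem[Mat1]{Mat1} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.
\bibitem[Mat2]{Mat2} P. Mattila, \emph{Fourier Analysis and Hausdorff Dimension}, Cambridge University Press, 2015.
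\bibitem[MO]{MO} P. Mattila and T. Orponen, \emph{Hausdorff dimension, intersections of projections and exceptional plane sections}, Proc. Amer. Math. Soc. 144 (2016), 3419--3430.
\bibitem[MY]{MY} C. G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. 154 (2001), 45--96.
\bibitem[PS]{PS} Y. Peres and W. Schlag, \emph{Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions}, Duke Math. J. 102 (2000), 193--251.
\bibitem[RS]{RS} M. Rams and K. Simon, \emph{Projections of fractal percolations}, Ergodic Theory Dynam. Systems 35 (2015), 530--545.
\bibitem[Sh]{Sh} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019), 319--391.
\bibitem[SS]{SS} P. Shmerkin and B. Solomyak, \emph{Absolute continuity of self-similar measures, their projections and convolutions}, Trans. Amer. Math. Soc. 368 (2016), 5125--5151.
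\bibitem[Ta]{Ta} Y. Takahashi, \emph{Sums of two self-similar Cantor sets}, arXiv:1808.05758.
\bibitem[Ts]{Ts} M. Tsujii, \emph{On the Fourier transforms of self-similar measures}, Dyn. Syst. 30 (2015), 468--484.
\end{thebibliography}

\end{document}
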